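\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{intremark}[subsection]{Remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\Fl}{\mathscr{F}\!\ell}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Bun}{\mathrm{Bun}}
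\newcommand{\HT}{\mathrm{HT}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Torsion-vanishing for quotients of buildings]{Torsion-vanishing for quotients of Bruhat--Tits buildings via uniformization at two primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue with torsion coefficients of Garland's vanishing theorem, for cocompact congruence lattices in classical $p$-adic groups with $p$ odd. Apart from three families of split groups over $\Q_p$, the mod $\ell$ cohomology is Eisenstein in every degree below the dimension of the building: for infinitely many auxiliary places $w$, the simply connected group at $w$ acts trivially on the cohomology of the $w$-adic congruence tower. Here $\ell$ is any prime different from the two residue characteristics, and the range of degrees is sharp. We also show that the generic part of the cohomology is concentrated in the top degree, for $\ell$ larger than the Coxeter number, unless the group is $\PGL_n/\Q_p$ with $n\ge5$ odd. The proof combines a Lefschetz theorem for the basic locus of a Shimura variety with Rapoport--Zink uniformization at two different primes.
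\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The generic part of the mod $\ell$ cohomology of a Shimura variety vanishes below the middle degree in great generality, by work of Caraiani--Scholze \cite{CS17,CS24}, Yang--Zhu \cite{YZ}, Caraiani--Shin \cite{CSh} and others. The non-archimedean counterpart of a Shimura variety is a finite complex $\Gamma\backslash\cB$, where $\cB$ is the Bruhat--Tits building of a simple $p$-adic group of rank $r$ and $\Gamma$ is a congruence lattice. With rational coefficients, much more is true for these complexes than for Shimura varieties: Garland \cite{Gar} and Casselman \cite{Cas} proved that $H^i(\Gamma\backslash\cB,\Q)=0$ for $0<i<r$. Their arguments rest on positivity and say nothing about $\F_\ell$-coefficients. In fact the literal statement is false modulo $\ell$, because finite congruence quotients of $\Gamma$ contribute to the cohomology. One can hope for the following substitute:
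\begin{itemize}
\item below degree $r$, the mod $\ell$ cohomology of a congruence tower of quotients of $\cB$ should contain no infinite-dimensional representations.
\end{itemize}

We prove such a statement for classical groups. Let $F$ be a totally real field. Let $G$ be an absolutely simple adjoint $F$-group which is compact at all real places and is of type $A$, $B$, $C$ or $D$. We exclude triality forms, and we count $B_2=C_2$ as type $B$. Let $v$ be a place of $F$ above an odd prime $p$, and assume that $G$ has rank $r\ge2$ over $F_v$. Let $\cB$ be the building of $G(F_v)$. For a sufficiently small compact open subgroup $K\subset G(\A_{F,f}^v)$, put
\[
X_K:=G(F)\backslash\big(\cB\times G(\A_{F,f}^v)/K\big).
\]
This is a finite complex of dimension $r$, whose components are the quotients of $\cB$ by congruence lattices. By Margulis's arithmeticity theorem, and leaving triality aside, every lattice in a classical simple $p$-adic group of rank at least $2$ is commensurable with a lattice of this kind. For a finite place $w$, let $G(F_w)^+$ be the image of $G^{\mathrm{sc}}(F_w)$. It has finite index in $G(F_w)$.

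\begin{theorem}\label{thm:main}
Assume that $G_{F_v}$ is not a split group of type $A$, $C$ or $D$ over $F_v=\Q_p$. Then there is an infinite set $W$ of finite places of $F$, not dividing $2p$, with the following property. Let $w\in W$ have residue characteristic $q$, let $\ell\ne p,q$ be a prime, and let $K^w\subset G(\A_{F,f}^{v,w})$ be sufficiently small. Then $G(F_w)^+$ acts trivially on
\[
\varinjlim_{K_w}H^i(X_{K^wK_w},\F_\ell)\qquad\text{for all } i<r .
\]
The residue characteristics of the places in $W$ have positive density. If $G$ is of type $B$, or of type $C$ or $D$ and non-split at $v$, then $W$ contains all but finitely many places.
\end{theorem}

In concrete terms, the homology below degree $r$ does not change as one goes up the tower.

\begin{corollary}\label{cor:main}
In the setting of Theorem~\ref{thm:main}, let $i<r$.
\begin{enumerate}
\item If $K'_w\subset K_w$ are open pro-$q$ subgroups of $G(F_w)^+$, then
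\[
H_i\big(X_{K^wK'_w},\Z[\tfrac1{pq}]\big)\xrightarrow{\ \sim\ }H_i\big(X_{K^wK_w},\Z[\tfrac1{pq}]\big).
\]
\item Fix a sufficiently small $K\subset G(\A^v_{F,f})$. There is a constant $M$ such that
\[
\dim H^i(X_{K^wK'_w},\F_\ell)\le M
\]
for all but finitely many $w\in W$, all open pro-$q$ subgroups $K'_w\subset G(F_w)$ and all $\ell\ne p,q$.
\end{enumerate}
\end{corollary}

The Euler characteristic of $X_K$ is non-zero and multiplicative in covers. Hence Theorem~\ref{thm:main} fails for $i=r$. Our second theorem is the direct analogue of torsion-vanishing for Shimura varieties. It covers most of the groups omitted above.

\begin{theorem}\label{thm:generic}
Assume that $G_{F_v}$ is not $\PGL_n/\Q_p$ with $n\ge5$ odd. Let $\ell\neq p$ be a prime larger than the Coxeter number of $G$. Let $q\ne p,\ell$ be an odd prime at which $\Res_{F/\Q}G$ is unramified. Let $K=K^qK_q$, with $K^q$ sufficiently small and $K_q$ hyperspecial. If a maximal ideal $\xi$ of the spherical Hecke algebra at $q$ is generic in the sense of \cite[Def.~1.1(1)]{YZ}, then
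\[
H^i(X_K,\overline{\F}_\ell)_\xi=0\qquad\text{for } i\ne r .
\]
\end{theorem}

\begin{intremark}
In degree $1$, statements of this kind follow from the congruence subgroup property when that is available, as it is for the groups of quadratic and hermitian forms. This is the input for the constructions of high-dimensional expanders in \cite{CL,DDL}. Theorem~\ref{thm:main} applies in all degrees below the rank, and it includes unitary groups of division algebras. For $\mathrm{SL}_N(\Z)$, Calegari--Emerton \cite{CE} proved that the action on completed homology is trivial in a stable range. For lattices in $\PGL_n$ and banal $\ell$, Thorne \cite{Tho} used Drinfeld uniformization to transfer a torsion-vanishing theorem from a Shimura variety to a $p$-arithmetic group. His argument is the closest precedent known to us for Theorem~\ref{thm:generic}.
\end{intremark}

\begin{intremark}
We do not obtain everything that one expects. We say nothing about $\ell=p$ or $\ell=q$, nor about the places outside $W$. For split groups of type $C$ and $D$ over $\Q_p$ we prove the Eisenstein property only in a shorter range (Remark~\ref{rem:split}). We assume that $p$ and $q$ are odd in order to quote \cite{ShW} and \cite{YZ}. The bound on $\ell$ in Theorem~\ref{thm:generic} is inherited from \cite{YZ}. Theorem~\ref{thm:main} does not depend on any torsion-vanishing theorem, and it uses neither the trace formula nor Galois representations.
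\end{intremark}

The proof has two new ingredients. The first is a Lefschetz theorem (Theorem~\ref{thm:lefschetz}). If the basic locus of a Shimura variety is uniformized by a $p$-adic group of rank $r$, then restriction to the basic locus is bijective on mod $\ell$ cohomology in degrees less than $r$, and injective in degree $r$. For example, the Siegel variety of genus $n$ has the same cohomology as its supersingular tube in degrees less than $\lfloor n/2\rfloor$. Like the semi-perversity theorems of \cite{CS17,CSh}, this comes from Artin vanishing along the Hodge--Tate period map; we follow the dimension count in \cite[\S IV.2]{Sch}. What makes the range come out exactly right is that every non-basic Newton stratum of the flag variety has codimension larger than $r$ (Lemma~\ref{lem:length}). Now let $H$ be a Hermitian inner form of $G$ whose basic locus at $v$ is uniformized by $G$. The Lefschetz theorem, together with a Hochschild--Serre spectral sequence of the kind used in \cite{SS,Far}, bounds the cohomology of $X_K$ in terms of the cohomology of the $v$-arithmetic subgroups of $H$. This already gives Theorem~\ref{thm:generic}.

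The second ingredient is to uniformize the \emph{same} Shimura variety at $w$. This expresses the low-degree $v$-arithmetic cohomology of $H$ as the cohomology of a $q$-adic period domain. The coefficients are the $v$-arithmetic cohomology groups of a second definite inner form of $G$. On the $H^0$ of the period domain, the group $H(F_w)^+$ acts trivially whatever the coefficients are. So the Eisenstein property passes from the second definite form to $H$ with a gain of one degree. The inner forms that appear close up into a cycle of length four, and Theorem~\ref{thm:main} follows by going around this cycle repeatedly.

\section{Notation}

Cohomology has $\F_\ell$-coefficients unless we say otherwise. The prime $\ell$ is always different from the residue characteristic of the analytic spaces that we consider. We ignore Tate twists.

\subsection{Over a local field}\label{ss:local}

Let $t$ be a prime and let $J$ be an adjoint $\Q_t$-simple group. Write $\rk J$ for its $\Q_t$-rank, and $J(\Q_t)^+$ for the image of $J^{\mathrm{sc}}(\Q_t)$. An abstract $\F_\ell$-representation of $J(\Q_t)$ is called \textbf{Eisenstein} if $J(\Q_t)^+$ acts trivially on it.

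If $\rk J\ge1$, then $J(\Q_t)^+$ is generated by unipotent one-parameter subgroups \cite[Thm.~7.6]{PR}. These are divisible, so $J(\Q_t)^+$ has no non-trivial homomorphism to an $\F_\ell$-vector space. In that case the Eisenstein representations are closed under subquotients and extensions.

Let $B(J)$ be the Kottwitz set and $\kappa$ the Kottwitz map. For $b\in B(J)$ put $d_b:=\langle2\rho,\nu_b\rangle$, where $\nu_b$ is the dominant Newton point. Thus $b$ is basic if and only if $d_b=0$. If $b_0$ is basic with $\sigma$-centralizer $J_{b_0}$, then twisting by $b_0$ gives a bijection $B(J_{b_0})\cong B(J)$. This bijection preserves $d_b$ and translates $\kappa$ by $\kappa(b_0)$.

\begin{lemma}\label{lem:length}
If $b\in B(J)$ is not basic and $\kappa(b)=0$, then $d_b\ge\rk J+1$.
\end{lemma}

\begin{proof}
Let $\widetilde W=W_a\rtimes\Omega$ be the Iwahori--Weyl group of $J$ over $\breve\Q_t$, formed with respect to a $\sigma$-stable alcove. Let $\widetilde S\subset W_a$ be the set of simple reflections. Then $\sigma$ has $\rk J+1$ orbits on $\widetilde S$. Since $J$ is $\Q_t$-simple, every orbit meets every connected component of the affine Dynkin diagram. So every proper $\sigma$-stable subset of $\widetilde S$ generates a finite group.

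By a theorem of He (\cite[Thm.~3.7]{He}, see also \cite[\S5]{HR}), the class $b$ is represented by a $\sigma$-straight element $x\in\widetilde W$. This element has length $d_b$, and $x\sigma(x)\cdots\sigma^{m-1}(x)$ has length $md_b$ for every $m\geq 1$. The image of $x$ in the coinvariants $\Omega_\sigma$ is $\kappa(b)=0$. After $\sigma$-conjugating by an element of $\Omega$, which does not change lengths, we may therefore assume that $x\in W_a$.

Suppose that $d_b\le\rk J$. Then a reduced expression for $x$ misses a $\sigma$-orbit in $\widetilde S$. So $x$ lies in a finite $\sigma$-stable subgroup of $W_a$. The numbers $md_b$ are then bounded, and $b$ is basic.
\end{proof}

\begin{example}
For $J=\PGL_n$, the isocrystal with slopes $\frac1k$ and $\frac{-1}{n-k}$ has $d_b=n$. So the bound is attained.
\end{example}

\subsection{Over a number field}\label{ss:global}

Let $F$, $G$, $v$, $p$ and $r$ be as in the introduction, and write $\A_f$ for the finite ad\`eles of $F$. An \emph{inner twist} of $G$ means a class in $H^1(F,G)$, which we confuse with the corresponding inner form $H$. For a place $u$ above $t$ we put $H_u:=\Res_{F_u/\Q_t}H_{F_u}$.

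Kottwitz \cite[Thm.~1.2, Prop.~2.6]{Kot} defines maps
\[
\inv_u\colon H^1(F_u,G)\to\pi_1(G)_{\Gal_{F_u}},
\]
which are bijective for finite $u$. A family of local classes, almost all trivial, comes from $H^1(F,G)$ if and only if its invariants have sum zero in $\pi_1(G)_{\Gal_F}$. The global class is then unique, by the Hasse principle \cite[Thm.~6.22]{PR}. Since $G$ is compact at infinity, complex conjugation acts on $\pi_1(G)$ by $-1$. Hence $\pi_1(G)_{\Gal_F}$ is killed by $2$.

In type $D_n$ we write $G=\mathrm{PGO}^+(A,*)$, for a central simple algebra $A$ of degree $2n$ with orthogonal involution. This singles out the coweight $\omega_1^\vee=(1,0,\dots,0)$ even when $n=4$.

A \textbf{classical cocharacter} is a non-trivial minuscule cocharacter $\mu=(\mu_\tau)_\tau$ of $\prod_{\tau\colon F\to\C}G_\tau$ such that, in type $D$, every non-trivial $\mu_\tau$ is conjugate to $\omega_1^\vee$. We take $\mu$ to factor through a maximal torus defined over $\R$. The element $\mu(-1)$ is then a $1$-cocycle at the real places, and its invariant at $\tau$ is the class of $\mu_\tau$. Let $H$ be an inner twist with these archimedean classes. Then $z\mapsto\mu(z/\bar z)$ defines a Shimura datum for $\Res_{F/\Q}H$ with Hodge cocharacter $\mu$. It is of type $A$, $B$, $C$ or $D^{\R}$, hence of abelian type \cite[\S2.3]{Del}. We denote it by $(H,\mu)$, and its complex Shimura varieties by $\Sh_K(H)$. If instead $H$ is \emph{definite}, that is, compact at infinity, then we let $\Sh_K(H)$ be the finite set $H(F)\backslash H(\A_f)/K$.

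A finite place $u$ above $t$ is \textbf{adapted} to $\mu$ if we have chosen an isomorphism $\C\cong\overline\Q_t$ under which every $\tau$ with $\mu_\tau\ne1$ induces $u$. In this case $\mu$ is a geometric cocharacter of $G_u$, and it has a class $\mu_u\in\pi_1(G)_{\Gal_{F_u}}$.

\begin{lemma}\label{lem:forms}
Let $v$ and $w$ be places of different residue characteristics, both adapted to $\mu$. For $m,n\in\Z$ there is a unique inner twist $G_{m,n}$ with the following local classes. It has invariant $m\mu_v$ at $v$ and $n\mu_w$ at $w$, and it is trivial at the other finite places. At infinity it is trivial if $m+n$ is even, and given by $\mu(-1)$ if $m+n$ is odd. For $n=0$ the place $w$ is not needed.
\end{lemma}

\begin{proof}
The classes $\mu_v$ and $\mu_w$, and the sum of the archimedean invariants of $\mu(-1)$, all have the same image in $\pi_1(G)_{\Gal_F}$. So the sum of the prescribed invariants is an even multiple of this image, and it vanishes.
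\end{proof}

A level subgroup away from some given places is \emph{sufficiently small} if its projection to $H(F\otimes\Q_t)$ is neat for some prime $t$ not lying below those places.

Let $H$ be a definite inner twist, or an inner twist with a Shimura datum as above. Let $\cB_n(H)$ be the set of $n$-simplices in the barycentric subdivision of the building of $H(F_v)$. These sets form a semi-simplicial set with contractible realization. The group $H(F_v)$ acts on it with compact open stabilizers $K_\sigma$ and finitely many orbits. For $K\subset H(\A_f^v)$ sufficiently small, put
\[
X_n(H,K):=\Big(\varprojlim_{K_v}\Sh_{KK_v}(H)\Big)\times^{H(F_v)}\cB_n(H)
=\bigsqcup_{\sigma\in H(F_v)\backslash\cB_n(H)}\Sh_{KK_\sigma}(H).
\]
This is a semi-simplicial smooth complex variety, and $X_n(H,K)$ is empty for large $n$. We define the \emph{$v$-arithmetic cohomology} of $H$ by
\[
N^i(H,K):=H^i(X_\bullet(H,K),\F_\ell).
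\]
It is functorial in $K$ and carries an action of the Hecke operators away from $v$. There is a Hecke-equivariant spectral sequence
\begin{equation}\label{eq:simplicial}
E_1^{n,j}=H^j(X_n(H,K))\Longrightarrow N^{n+j}(H,K).
\end{equation}
Note that $N^i(G,K)=H^i(X_K,\F_\ell)$.

Let $w\ne v$ be a finite place. We put
\[
N^i(H,K^w):=\varinjlim_{K_w}N^i(H,K^wK_w),
\]
which is a smooth representation of $H(F_w)$. We consider the following assertion, which is vacuous for $i<0$.
\begin{itemize}
\item[$\mathbf{E}(H,i)$:] $N^j(H,K^w)$ is Eisenstein for all $j\le i$ and all sufficiently small $K^w$.
\end{itemize}

\section{Basic loci of Shimura varieties}

We first collect the geometric input and prove the Lefschetz theorem. We then deduce the main theorems from two comparison statements, which are proved in \S\ref{s:global}.

\subsection{Local and global Shimura varieties}\label{ss:input}

Let $(H,\mu)$ be as in \S\ref{ss:global}, and let $d$ be the dimension of its Shimura varieties. Let $u$ be an adapted place, lying above $t\ne\ell$. All analytic spaces are taken over $\C_t$.

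Let $b\in B(H_u,\mu^{-1})$ be the basic element, so that $\kappa(b)=-\mu_u$. Let $J$ be the definite inner twist with
\begin{equation}\label{eq:J}
\inv_u(J)=\inv_u(H)-\mu_u,\qquad \inv_{u'}(J)=\inv_{u'}(H)\quad\text{for finite }u'\ne u .
\end{equation}
It exists by the argument of Lemma~\ref{lem:forms}, and $J_u$ is the $\sigma$-centralizer of $b$. We say that \emph{$J$ uniformizes $(H,\mu)$ at $u$}.

Let $\cM$ be the local Shimura variety of infinite level attached to $H_u$, $b$ and $\mu^{-1}$; see \cite[Lectures 23, 24]{SW}. It carries commuting actions of $H(F_u)$ and $J(F_u)$. It has two equivariant period maps
\[
\Fl\supset U\xleftarrow{\ \pi_{\HT}\ }\cM\xrightarrow{\ \pi_{\mathrm{GM}}\ }U'\subset\Fl' .
\]
Here $\Fl$ and $\Fl'$ are flag varieties of dimension $d$. They parametrize minuscule modifications of the trivial $H_u$-bundle and of the bundle $\mathcal E_b$ on the Fargues--Fontaine curve. Each is stratified by the isomorphism class $b'$ of the modified bundle, and $U$, $U'$ are the open basic strata. The map $\pi_{\HT}$ is a $J(F_u)$-torsor, and $\pi_{\mathrm{GM}}$ is an $H(F_u)$-torsor. The situation is symmetric in $H_u$ and $J_u$.

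We use the following two local results.
\begin{itemize}
\item[\textbf{(L1)}] The strata are locally closed and stable under generalization. The stratum indexed by $b'$ has Krull dimension $d-d_{b'}$ (\cite[Prop.~4.2.23]{CS17}, \cite[\S5]{CFS}).
\item[\textbf{(L2)}] If $\rk H_u,\rk J_u\ge1$, then $\pi_0(\cM)$ is a torsor under $H(F_u)/H(F_u)^+$. By symmetry it is also a torsor under $J(F_u)/J(F_u)^+$.
\end{itemize}
Statement (L2) is the theorem of Gleason--Lim--Xu \cite[\S1]{GLX} on Hodge--Newton irreducible pairs; see also \cite{GL}. It applies because $b$ is basic, $H_u$ is $\Q_t$-simple and $\mu\ne1$.

The classes $b'$ that occur in $\Fl$ have trivial Kottwitz invariant when viewed in $B(J_u)$. Those that occur in $\Fl'$ have trivial Kottwitz invariant in $B(H_u)$. So Lemma~\ref{lem:length} gives
\begin{equation}\label{eq:codim}
d_{b'}\ge\rk J_u+1\ \text{ on }\Fl\smallsetminus U,\qquad d_{b'}\ge\rk H_u+1\ \text{ on }\Fl'\smallsetminus U'.
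\end{equation}

For neat $K\subset H(\A_f)$, let $j\colon\cS_K\hookrightarrow\cS_K^*$ be the analytification of $\Sh_K(H)$ and of its minimal compactification. The first global result that we use is the following.
\begin{itemize}
\item[\textbf{(G1)}] There is a Hodge--Tate period map $\pi\colon\varprojlim_{K_t}\cS^*_{K^tK_t}\to\Fl$. It is equivariant at $u$ and invariant under the Hecke action away from $u$. Moreover, $\Fl$ has a basis of affinoid open subsets whose preimages are pulled back from affinoid open subsets at finite level.
\end{itemize}
This is due to Scholze \cite{Sch} and Caraiani--Scholze \cite{CS17} in the Hodge type case. For abelian type, see Hansen--Johansson \cite{HJ} and Boxer--Pilloni \cite[\S4.4]{BP}.

The \textbf{basic locus} $\cV_K\subset\cS_K$ is the open subspace whose preimage at infinite level is the part of $\pi^{-1}(U)$ outside the boundary. It is partially proper. Let $\cV_K^\circ$ be its intersection with the good reduction locus, which is a quasi-compact open subset of $\cS_K$; see \cite[\S1.2]{DvHKZ}. Thus $\cV_K^\circ$ is the tube over the basic Newton stratum of the special fiber.
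\begin{itemize}
\item[\textbf{(G2)}] If $t$ is odd, there are an identification $J(\A_f^u)=H(\A_f^u)$ and an $H(\A_f)$-equivariant isomorphism of towers
\[
\cV^\circ_{K^uK_u}\cong J(F)\backslash\big(\cM/K_u\times J(\A_f^u)/K^u\big).
\]
\end{itemize}
This is the uniformization theorem of Rapoport--Zink \cite{RZ}, as extended to all Shimura varieties of abelian type by Shen--Wu \cite[Thms.~1.2 and 4.39]{ShW}. The cocharacter $\mu$ is trivial at the other places above $t$, so we have absorbed these places into the second factor.

\subsection{A Lefschetz theorem}

We keep the notation of \S\ref{ss:input}.

\begin{thm}\label{thm:lefschetz}
For neat $K$, the fiber of the restriction map
\[
R\Gamma(\cS_K,\F_\ell)\to R\Gamma(\cV_K,\F_\ell)
\]
is concentrated in degrees greater than $\rk J_u$.
\end{thm}

\begin{proof}
Taking derived invariants under a finite group preserves lower bounds on degrees. So we may shrink $K$, and assume that $K=K^tK_t$ with $K_t$ a pro-$t$ group. Put $c:=\rk J_u+1$ and $Z:=\Fl\smallsetminus U$.

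Let $\rho$ be the morphism, induced by $\pi$, from the \'etale site of $\varprojlim_{K'_t}\cS^*_{K^tK'_t}$ to the topological space $|\Fl|$. By (G1), every stalk of $R^m\rho_*j_!\F_\ell$ is a filtered colimit of groups $H^m(Y,j_!\F_\ell)$, where $Y$ is an affinoid open subset at finite level. Apply rigid-analytic Artin vanishing \cite[Thm.~7.3]{BM} to $Y$ and to its intersection with the boundary, which has dimension less than $d$. We find that
\[
R^m\rho_*j_!\F_\ell=0\qquad\text{for }m>d.
\]

The set $Z$ is closed and stable under generalization, so it is an intersection of quasi-compact open subsets. Hence the cohomology of $j_!\F_\ell$ on $\pi^{-1}(Z)$ is the cohomology of $R\rho_*j_!\F_\ell$ on the spectral space $|Z|$. A chain of specializations in $Z$ stays in one stratum. So $\dim|Z|\le d-c$, by (L1) and \eqref{eq:codim}. The cohomological dimension of a spectral space is at most its Krull dimension \cite[Cor.~4.6]{Sche}. Therefore
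\[
H^m(\pi^{-1}(Z),j_!\F_\ell)=0\qquad\text{for }m>2d-c .
\]

Let $Z_K\subset\cS_K^*$ be the image of $\pi^{-1}(Z)$. The group displayed above is the colimit of the groups $H^m(Z_{K^tK'_t},j_!\F_\ell)$ over $K'_t\subset K_t$. The transition maps are injective, because away from the boundary the coverings are finite \'etale of degree prime to $\ell$. So $R\Gamma(Z_K,j_!\F_\ell)$ is concentrated in degrees at most $2d-c$. It sits in the excision triangle
\[
R\Gamma_c(\cV_K,\F_\ell)\to R\Gamma_c(\cS_K,\F_\ell)\to R\Gamma(Z_K,j_!\F_\ell).
\]
Both $\cV_K$ and $\cS_K$ are smooth and partially proper of dimension $d$. By Poincar\'e duality \cite[\S7.5]{Hub}, the fiber in the statement is $R\Gamma(Z_K,j_!\F_\ell)^\vee[-2d]$. This lies in degrees at least $c$.
\end{proof}

\begin{cor}\label{cor:good}
If $t$ is odd and $\rk J_u\ge1$, then $\cV_K=\cV_K^\circ$. In particular, \textup{(G2)} describes the whole basic locus.
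\end{cor}

\begin{proof}
The open immersion $\cV_K^\circ\subset\cV_K$ is quasi-compact. By (G2), the set $\cV_K^\circ$ is the image of a partially proper space, so it is stable under specialization. Hence it is also closed in $\cV_K$.

By Theorem~\ref{thm:lefschetz}, the intersection of $\cV_K$ with each connected component of $\cS_K$ is connected. The tower $\cV^\circ_K$ is non-empty and stable under $H(\A_f)$, and this group permutes the components of the Shimura tower transitively. So $\cV_K^\circ$ meets every component, and the claim follows.
\end{proof}

\subsection{Choosing the cocharacter}\label{ss:choice}

Suppose that $v$ and $w$ are adapted to $\mu$. With the notation of Lemma~\ref{lem:forms}, put
\[
r':=\rk\,(G_{1,0})_v,\qquad s:=\rk G_w,\qquad s':=\rk\,(G_{0,-1})_w .
\]
Thus $r'$ is the rank of the twist of $G_v$ by $\mu_v$, and $s'$ is the rank of the twist of $G_w$ by $-\mu_w$.

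\begin{lemma}\label{lem:choice}
Under the hypothesis of Theorem~\ref{thm:main}, there are a classical cocharacter $\mu$ and a set $W$ of places not dividing $2p$ such that $v$ and all $w\in W$ are adapted to $\mu$, and
\[
\min(r',s,s')\ge r-1\qquad\text{for all }w\in W .
\]
The set $W$ is as large as asserted in Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
Suppose first that $G$ is of type $B$, or that $G$ is non-split at $v$. We take $\mu$ to be non-trivial at a single embedding $\tau$. Then every finite place can be made adapted. The following ranks come from the classification of classical groups over $p$-adic fields \cite[\S4]{Tits}.

\emph{Type $B_n$.} Every local form has rank $n$ or $n-1$. Let $W$ consist of all places not dividing $2p$.

\emph{Type $C_n$.} The local forms have rank $n$ or $\lfloor n/2\rfloor$, and $r=\lfloor n/2\rfloor$. Take the same set $W$.

\emph{Type $D_n$.} Here $r\le n-1$. The coweight $\omega_1^\vee$ lifts to $\mathrm{SO}_{2n}$, so twisting by $\pm\mu_u$ does not change the Brauer class of $A\otimes F_u$. If this class is trivial, the rank is at least $n-2$. Otherwise the rank is $(n-a)/2$, where $0\le a\le3$ and $a\equiv n \pmod 2$. So in the second case the possible ranks differ by at most $1$. In both cases we get $r'\ge r-1$. Let $W$ consist of the places not dividing $2p$ at which $A$ splits.

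\emph{Type $A_{n-1}$.} Here $n\ge3$, and $G$ is a unitary group for a CM extension $E/F$. At a place that does not split in $E$, every inner form has rank between $\lceil n/2\rceil-1$ and $\lfloor n/2\rfloor$. Let $W$ consist of these places, omitting those that divide $2p$. If $v$ does not split in $E$, any minuscule $\mu_\tau\neq 1$ will do. If $v$ splits, then $G(F_v)=\PGL_m(D)$ with $D\ne F_v$, so $r=m-1<n/2$. The non-trivial minuscule coweights represent all non-zero classes in $\pi_1(G)=\Z/n$. We choose $\mu_\tau$ so that $G_{1,0}$ is split at $v$, and then $r'=n-1$.

It remains to treat the case where $G$ is split at $v$ and $F_v\ne\Q_p$. Let $\widetilde F\subset\C$ be a finite Galois extension of $\Q$ that splits the Dynkin diagram $\bigsqcup_\tau\Delta_\tau$ of $\Res_{F/\Q}G$. Fix $\C\cong\overline\Q_p$, with decomposition group $D_p\subset\Gal(\widetilde F/\Q)$, and let $\tau$ be an embedding that induces $v$. The orbit $D_p\tau$ has $[F_v:\Q_p]\ge2$ elements. Choose $g\in D_p$ with $g\tau\ne\tau$. Choose also a non-trivial minuscule coweight $\lambda$ of $G_\tau$, equal to $\omega_1^\vee$ in type $D$. Then
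\[
\mu:=\lambda-g\lambda
\]
is a classical cocharacter, the place $v$ is adapted to it, and $\mu_v=0$.

By the Chebotarev density theorem, there is a set of primes $q\nmid 2p$ of positive density such that $\Res_{F/\Q}G$ is unramified at $q$ and some isomorphism $\C\cong\overline\Q_q$ has decomposition group $\langle g\rangle$. For such a $q$, the embeddings $\tau$ and $g\tau$ induce the same place $w$, and $\mu_w=0$. The stabilizer of $\tau$ in $\langle g\rangle$ is contained in its stabilizer in $D_p$, which acts trivially on $\Delta_\tau$. So the quasi-split group $G_{F_w}$ is split. Hence $r'=s=s'=r$, and we let $W$ be the set of these places $w$.
\end{proof}

\subsection{The main theorems}

The two uniformizations enter through the following two propositions. In each of them $J$ is given by \eqref{eq:J}.

\begin{prop}\label{prop:v}
Let $J$ uniformize $(H,\mu)$ at $v$, and let $\ell\ne p$. Assume that
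\[
0\le i\le\min(\rk J_v-1,\ 2\rk H_v+1).
\]
Then there is a map $N^i(J,K)\to N^i(H,K)$ whose kernel has a finite filtration by subquotients of the groups
\[
N^{i-k-1}(J,K)\otimes H^k(\Fl'),\qquad 1\le k\le i-1 .
\]
The map and the filtration are compatible with change of level and with the Hecke action away from $v$. This action is trivial on $H^k(\Fl')$.
\end{prop}

\begin{prop}\label{prop:w}
Let $J$ uniformize $(H,\mu)$ at a place $w\nmid2p\ell$, and assume that $\rk H_w,\rk J_w\ge1$. If $i\le\rk J_w$, then $\mathbf E(J,i-1)$ implies $\mathbf E(H,i)$.
\end{prop}

We grant these for the moment.

\begin{thm}\label{thm:cycle}
Let $v$ and $w\nmid 2p$ be adapted to a classical cocharacter $\mu$, and let $\ell$ differ from their residue characteristics. Assume that $r',s,s'\ge1$. Then $\mathbf E(G,i)$ holds for
\[
i\le\min(r-1,\ r',\ s+1,\ s').
\]
\end{thm}

\begin{proof}
We first draw a consequence of Proposition~\ref{prop:v}. Suppose that $J$ uniformizes $H$ at $v$ and that $\rk H_w\geq1$. Pass to the colimit over $K_w$ and argue by induction on the degree. Since Eisenstein representations are closed under subquotients and extensions, we get
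\begin{equation}\label{eq:down}
\mathbf E(H,m)\Longrightarrow\mathbf E(J,m)\qquad\text{if } m\le\min(\rk J_v-1,\ 2\rk H_v+1).
\end{equation}

By \eqref{eq:J}, the uniformizing groups of the two Shimura data below are as follows.
\[
\begin{array}{c|cc}
\text{Shimura datum}&\text{at }v&\text{at }w\\ \hline
(G_{1,0},\ \mu)&G&G_{1,-1}\\
(G_{0,-1},\ \mu^{-1})&G_{1,-1}&G
\end{array}
\]
The groups $G$, $G_{1,0}$, $G_{1,-1}$ and $G_{0,-1}$ have ranks $(r,s)$, $(r',s)$, $(r',s')$ and $(r,s')$ at $(v,w)$. For $i$ in the stated range we therefore have the following four implications.
\begin{align*}
\mathbf E(G,i-2)&\Longrightarrow\mathbf E(G_{0,-1},i-1)&&\text{by Proposition~\ref{prop:w}, as } i-1\le s;\\
\mathbf E(G_{0,-1},i-1)&\Longrightarrow\mathbf E(G_{1,-1},i-1)&&\text{by \eqref{eq:down}, as } i-1\le\min(r'-1,2r+1);\\
\mathbf E(G_{1,-1},i-1)&\Longrightarrow\mathbf E(G_{1,0},i)&&\text{by Proposition~\ref{prop:w}, as } i\le s';\\
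\mathbf E(G_{1,0},i)&\Longrightarrow\mathbf E(G,i)&&\text{by \eqref{eq:down}, as } i\le\min(r-1,2r'+1).
\end{align*}
The assertion $\mathbf E(G,i)$ is vacuous for $i<0$, so the theorem follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\mu$ and $W$ from Lemma~\ref{lem:choice}. Then $r',s,s'\ge r-1\ge1$, and Theorem~\ref{thm:cycle} gives $\mathbf E(G,r-1)$.
\end{proof}

\begin{remark}\label{rem:split}
Suppose that $G$ is split over $F_v=\Q_p$, and take $\mu$ non-trivial at one embedding. For all but finitely many $w$, Theorem~\ref{thm:cycle} gives $\mathbf E(G,n-2)$ in type $D_n$ and $\mathbf E(G,\lfloor n/2\rfloor)$ in type $C_n$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Write $N^j:=N^j(G,K^w)$. If $K'_w$ is an open pro-$q$ subgroup, then $H^j(X_{K^wK'_w},\F_\ell)=(N^j)^{K'_w}$.

(1) By Theorem~\ref{thm:main}, the covering $X_{K^wK'_w}\to X_{K^wK_w}$ induces isomorphisms on mod $\ell$ homology in degrees less than $r$, for all $\ell\ne p,q$. Its degree is a power of $q$. Over $\Z[\frac1{pq}]$, the transfer therefore splits the chain complex of the source as a direct sum. One summand is the chain complex of the target, and the other is a perfect complex $D$. For $i<r$ and $\ell\neq p,q$ we have $H_i(D)/\ell\subset H_i(D\otimes\F_\ell)=0$. Since $H_i(D)$ is finitely generated, it vanishes.

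(2) It is enough to bound $\dim N^i$. For almost all $w$ we have $K=K^wK_w$ with $K^w$ sufficiently small. Put $K_w^+:=K_w\cap G(F_w)^+$. Its index in $K_w$ is at most $|H^1(F_w,Z)|$, where $Z$ is the center of $G^{\mathrm{sc}}$, and this is bounded independently of $w$. So $X_{K^wK_w^+}$ has a bounded number of cells. In the Hochschild--Serre spectral sequence for $K_w^+$ we have $E_2^{a,j}=H^a(K_w^+,\F_\ell)\otimes N^j$ for $j<r$. Hence
\[
\dim N^i\le\dim H^i(X_{K^wK_w^+},\F_\ell)+\sum_{j<i}\dim H^{i-j+1}(K_w^+,\F_\ell)\cdot\dim N^j .
\]
By induction on $i$, it remains to bound $\dim H^a(K_w^+,\F_\ell)$ in terms of $a$ and $e:=\dim G$.

This group embeds into $H^a(P,\F_\ell)$, where $P$ is a Sylow $\ell$-subgroup of $K_w^+$. The group $P$ is a finite $\ell$-subgroup of $\mathrm{GL}_e(F_w)$, so it is monomial over $\overline F_w$. It therefore has a normal abelian subgroup with at most $e$ generators and of index at most $e!$. The Hochschild--Serre spectral sequence for this subgroup gives the required bound.
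\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
We claim that there is a classical cocharacter $\mu$, with $v$ adapted, such that $r-1\le2r'+1$. If the hypothesis of Theorem~\ref{thm:main} holds, this follows from Lemma~\ref{lem:choice}. Otherwise $G$ is split over $F_v=\Q_p$, and we take $\mu$ non-trivial at one embedding. In type $C_n$ we get $r'=\lfloor n/2\rfloor$, and in type $D_n$ we get $r'=n-2$. For $\PGL_{2m}$ we take $\mu=\omega_m^\vee$ and get $r'=m-1$. For $\PGL_3$ we have $r-1=1$. So the claim holds in every case.

Let $H:=G_{1,0}$, so that $G$ uniformizes $(H,\mu)$ at $v$. The dimension $d$ is the number of roots that pair to $1$ with $\mu$. In a factor where $\mu$ is non-trivial, each node of the Dynkin diagram gives such a root, namely the sum of the simple roots on the path from that node to the node of $\mu$. Hence $d\ge r$.

By \cite[Thm.~1.5]{YZ}, we have $H^j(\Sh_{KK_\sigma}(H),\overline\F_\ell)_\xi=0$ for all $j<d$ and all $\sigma$. By \eqref{eq:simplicial}, it follows that $(N^i(H,K)\otimes\overline\F_\ell)_\xi=0$ for $i<r$. Proposition~\ref{prop:v} and induction on $i$ now give $H^i(X_K,\overline\F_\ell)_\xi=0$ for $i<r$. There is no cohomology above degree $r$, since $\dim X_K=r$.
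\end{proof}

\section{Some local cohomology}

This section is purely local, and we use the notation of \S\ref{ss:input}. We need to know the low-degree cohomology of the two period domains.

\subsection{Constant coefficients}

\begin{lemma}\label{lem:purity}
The restriction map $H^k(\Fl)\to H^k(U)$ is bijective for $k\le2\rk J_u$. The restriction map $H^k(\Fl')\to H^k(U')$ is bijective for $k\le2\rk H_u$. In these ranges $H(F_u)$ acts trivially on $H^k(U)$, and $J(F_u)$ acts trivially on $H^k(U')$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $U$. We use two results of Fargues--Scholze \cite[\S IV.1]{FS}. The stratum $\Bun_{H_u}^{b'}$ is $\ell$-cohomologically smooth of dimension $-d_{b'}$. The Beauville--Laszlo map
\[
[\Fl/H(F_u)]\to\Bun_{H_u}\times\operatorname{Spd}\C_t
\]
is $\ell$-cohomologically smooth of dimension $d$.

Let $\Fl^{b'}\subset\Fl$ be a stratum, and let $K_u\subset H(F_u)$ be an open pro-$t$ subgroup. By these results, $[\Fl^{b'}/K_u]$ is $\ell$-cohomologically smooth of dimension $d-d_{b'}$. Duality then gives $H^m_c(\Fl^{b'})^{K_u}=0$ for $m>2(d-d_{b'})$. Compactly supported cohomology is a smooth representation, so $H^m_c(\Fl^{b'})$ itself vanishes in this range.

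Put $c:=\rk J_u+1$. By \eqref{eq:codim} and excision, $H^m(\Fl\smallsetminus U)=0$ for $m>2d-2c$. So $H^m_c(U)\to H^m(\Fl)$ is bijective for $m\ge2d-2c+2$. By Poincar\'e duality, $H^k(\Fl)\to H^k(U)$ is bijective for $k\le2c-2$. Finally, $H(F_u)$ acts on $\Fl$ through a connected algebraic group, so it acts trivially on $H^k(\Fl)$.
\end{proof}

\subsection{Coefficients in a smooth representation}

Let $\Pi$ be a smooth $\F_\ell$-representation of $J(F_u)$. The torsor $\cM\to U$ turns it into an $H(F_u)$-equivariant \'etale sheaf
\[
\cL(\Pi):=\cM\times^{J(F_u)}\Pi
\]
on $U$. The functor $\cL$ is exact.

\begin{lemma}\label{lem:coeff}
Assume that $\rk H_u,\rk J_u\ge1$. The $H(F_u)$-representation $H^k(U,\cL(\Pi))$ is Eisenstein in each of the following cases:
\begin{enumerate}
\item $k=0$ and $\Pi$ is arbitrary;
\item $k\le2\rk J_u$, and $\Pi$ is Eisenstein and finite-dimensional.
\end{enumerate}
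\end{lemma}

\begin{proof}
(1) A section of $\cL(\Pi)$ is a locally constant $J(F_u)$-equivariant function $|\cM|\to\Pi$. It factors through $\pi_0(\cM)$, on which $H(F_u)^+$ acts trivially by (L2).

(2) By (L2), the natural map $\cM/J(F_u)^+\to U\times\pi_0(\cM)$ is a map of torsors over $U$ under the finite group $J(F_u)/J(F_u)^+$. So it is an isomorphism. It is $H(F_u)^+$-equivariant, for the trivial action on $\pi_0(\cM)$. Hence $\cL(\Pi)$ is constant as an $H(F_u)^+$-equivariant sheaf. Thus $H^k(U,\cL(\Pi))\cong H^k(U)\otimes\Pi$, with $H(F_u)^+$ acting only on the first factor. We conclude by Lemma~\ref{lem:purity}.
\end{proof}

\section{Global arguments}\label{s:global}

We now prove Propositions~\ref{prop:v} and~\ref{prop:w}. This completes the proof of the results stated in the introduction.

Let $J$ uniformize $(H,\mu)$ at $u\in\{v,w\}$. In both propositions $u$ has odd residue characteristic and $\rk J_u\ge1$, so Corollary~\ref{cor:good} applies. Analytify $X_\bullet(H,K)$ at $u$. This does not change its cohomology, by Huber's comparison theorem \cite[\S3.8]{Hub} and \eqref{eq:simplicial}. The basic loci are compatible with the action of $H(\A_f)$, so they form a semi-simplicial open subspace $\cV_{K,\bullet}$. We apply Theorem~\ref{thm:lefschetz} in each simplicial degree, and note that totalization preserves lower bounds on degrees. It follows that the Hecke-equivariant restriction map
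\begin{equation}\label{eq:restrict}
N^i(H,K)\to H^i(\cV_{K,\bullet})
\end{equation}
is injective for $i\le\rk J_u$ and bijective for $i<\rk J_u$.

\subsection{Uniformization at $v$}

\begin{proof}[Proof of Proposition~\ref{prop:v}]
Put
\[
\cM_n:=\cM\times^{H(F_v)}\cB_n(H)=\bigsqcup_\sigma\cM/K_\sigma .
\]
By (G2) and Corollary~\ref{cor:good},
\[
\cV_{K,\bullet}=J(F)\backslash\big(\cM_\bullet\times J(\A_f^v)/K\big).
\]
As $K$ is sufficiently small, the quotient map is an \'etale torsor under the discrete group $J(F)$.

The period map $\pi_{\mathrm{GM}}$ induces \'etale maps $f_n\colon\cM_n\to U'$. The geometric fibers of $f_\bullet$ are isomorphic to $\cB_\bullet(H)$. The building is contractible, so the complex $f_{\bullet!}\F_\ell$ is a resolution of the constant sheaf on $U'$. Applying $R\mathrm{Hom}(-,\F_\ell)$ gives $H^k(\cM_\bullet)=H^k(U')$. The Hochschild--Serre spectral sequence for $J(F)$ therefore reads
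\[
E_2^{a,k}=H^a\Big(J(F),\Map\big(J(\A_f^v)/K,\,H^k(U')\big)\Big)\Longrightarrow H^{a+k}(\cV_{K,\bullet}).
\]
It is functorial in the permutation module $\F_\ell[J(\A_f^v)/K]$. Hence it is compatible with change of level and with Hecke operators.

Let $k\le2\rk H_v$. By Lemma~\ref{lem:purity}, we have $H^k(U')=H^k(\Fl')$ with trivial $J(F)$-action. The building of $J(F_v)$ is contractible, and $J(F)$ acts freely on its product with $J(\A_f^v)/K$. Thus
\[
E_2^{a,k}=N^a(J,K)\otimes H^k(\Fl')\qquad\text{for }k\le2\rk H_v .
\]

Since $i<\rk J_v$, the map \eqref{eq:restrict} is bijective. So the edge map $E_2^{i,0}\to H^i(\cV_{K,\bullet})$ is a map $N^i(J,K)\to N^i(H,K)$. Its kernel is filtered by the images of the differentials
\[
d_{k+1}\colon E_{k+1}^{i-k-1,k}\to E_{k+1}^{i,0},\qquad1\le k\le i-1 .
\]
All these $k$ satisfy $k\le2\rk H_v$, so the graded pieces are as claimed.
\end{proof}

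\subsection{Uniformization at $w$}

\begin{proof}[Proof of Proposition~\ref{prop:w}]
Now $\cM$ and $U$ are the local spaces at $w$. We have $J(F_v)=H(F_v)$, so the two groups share the building $\cB_\bullet$. Fix a sufficiently small $K^w$, and put
\[
Y_n:=J(F)\backslash\big(\cB_n\times J(\A_f^v)/K^w\big).
\]
Since $J$ is definite, this is a profinite set with a continuous action of $J(F_w)$. The spaces $C(Y_n)$ of locally constant $\F_\ell$-valued functions form a bounded complex of smooth $J(F_w)$-representations. Its cohomology groups are
\[
H^j(C(Y_\bullet))=N^j(J,K^w).
\]

Put $\cV_{\infty,n}:=(\cM\times Y_n)/J(F_w)$. The group $H(F_w)$ acts on this space through $\cM$. By (G2) and Corollary~\ref{cor:good}, for each compact open subgroup $K_w\subset H(F_w)$ there is a $K_w$-torsor
\[
\cV_{\infty,\bullet}\to\cV_{K^wK_w,\bullet}.
\]
Let $q$ be the residue characteristic of $w$. If $K_w$ is pro-$q$, then pullback along this torsor is injective on cohomology, because averaging over $K_w$ gives a retraction. Combining this with \eqref{eq:restrict}, we obtain $H(F_w)$-equivariant injections
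\[
N^m(H,K^w)\hookrightarrow H^m(\cV_{\infty,\bullet})\qquad\text{for }m\le\rk J_w .
\]
So it suffices to show that $H^m(\cV_{\infty,\bullet})$ is Eisenstein for $m\le i$.

The map $\pi_{\HT}$ induces maps $g_n\colon\cV_{\infty,n}\to U$. After pullback to $\cM$, the map $g_n$ becomes the projection $\cM\times Y_n\to\cM$. Hence $Rg_{n*}\F_\ell=\cL(C(Y_n))$, placed in degree $0$. Since $\cL$ is exact, we obtain an $H(F_w)$-equivariant spectral sequence
\[
E_2^{k,j}=H^k\big(U,\cL(N^j(J,K^w))\big)\Longrightarrow H^{k+j}(\cV_{\infty,\bullet}).
\]

Consider a term with $k+j\le i$. If $k=0$, it is Eisenstein by Lemma~\ref{lem:coeff}(1). If $k\ge1$, then $j\le i-1$, so $N^j(J,K^w)$ is Eisenstein by hypothesis. It is then equal to its invariants under an open pro-$q$ subgroup of $J(F_w)^+$. These invariants are the cohomology of a finite complex, so $N^j(J,K^w)$ is finite-dimensional. As $k\le i\le\rk J_w$, the term is Eisenstein by Lemma~\ref{lem:coeff}(2).

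Eisenstein representations are closed under subquotients and extensions. Hence $H^m(\cV_{\infty,\bullet})$ is Eisenstein for all $m\le i$.
\end{proof}

\end{document}
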